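\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\HH{\mathbb H}
\def\Mbar{\overline{\mathcal M}}
\def\T{\mathcal T}
\def\GW{\mathrm{GW}}
\def\pr{\mathrm{pr}}
\def\ev{\mathrm{ev}}
\def\id{\mathrm{id}}
\def\p{\partial}

\begin{document}

\begin{center}
{\LARGE\bf The $C^0$ Invariance of Genus Zero\\[4pt] Gromov-Witten Invariants}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that a homeomorphism of closed symplectic manifolds which is locally a uniform limit of symplectic embeddings preserves the genus zero Gromov-Witten invariants, up to a sign that is multiplicative in the curve class. In particular the two manifolds have isomorphic quantum cohomology rings.
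\end{abstract}

\section{Introduction and Preliminary}

The construction of Gromov-Witten invariants rests on analysis that uses the smooth structure of the target. The gluing estimates of Li and Sheng \cite{LS} and of Fukaya, Oh, Ohta and Ono \cite{FOOO}, for instance, involve many derivatives of the almost complex structure. On the other hand, by the theorem of Gromov and Eliashberg, a diffeomorphism which is a uniform limit of symplectic maps is symplectic, and this leads to the notion of a topological symplectic manifold. We show that in genus zero the invariants depend, up to signs, only on the underlying topological symplectic manifold. We first fix the notions and then state the result.

\subsection{Symplectic homeomorphisms}\label{s_homeo}

Let $(M,\omega)$ and $(M',\omega')$ be closed connected symplectic manifolds. A homeomorphism $\varphi:M\to M'$ is called \emph{symplectic} if there are a finite open cover $\{O_i\}$ of $M$ and, for each $i$, a sequence of symplectic embeddings $f_i^\nu:O_i\to M'$ with
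\begin{equation}\label{P1}
\varphi^{-1}\circ f_i^\nu\longrightarrow \id\quad\mbox{uniformly on } O_i\mbox{ as }\nu\to\infty .
\end{equation}
A degree argument shows that $\varphi$ preserves orientation, and that
\begin{equation}\label{P2}
\varphi(C)\subset f_i^\nu(O_i)\quad\mbox{for any compact } C\subset O_i \mbox{ and all large }\nu .
\end{equation}
So the symplectic maps $g^\nu_{ij}=(f_i^\nu)^{-1}\circ f_j^\nu$ are eventually defined on any compact subset of $O_i\cap O_j$, and tend there uniformly to the identity. We often omit the index $\nu$.

This local notion (cf.\ \cite{CG}) is the notion of isomorphism for topological symplectic manifolds. If $\varphi$ is a limit of global symplectomorphisms, there is nothing to prove about the invariants. In general no way of patching the $f_i^\nu$ is available. Their derivatives are not controlled, so $\varphi$ does not transport almost complex structures or holomorphic curves.

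Symplectic homeomorphisms preserve smooth coisotropic submanifolds whose images are smooth \cite{HLS}. But they can change the area of a symplectic disc \cite{BO}, and the Arnold conjecture fails for their Hamiltonian analogues \cite{BHS}. Cristofaro-Gardiner and Zhang \cite{CZ} associate a bi-Lipschitz structure to a topological symplectic manifold, which gives information in dimension four. We know of no earlier result on the behaviour of Gromov-Witten invariants.

\subsection{Genus zero invariants}

Let $\Gamma(M)$ be the quotient of $\pi_2(M)$ by the subgroup generated by the elements $A-\gamma\cdot A$, $\gamma\in\pi_1(M)$. If $M$ is simply connected then $\Gamma(M)=H_2(M;\Z)$. A stable map of genus zero has a class in $\Gamma(M)$, which is locally constant in the Gromov topology. For $A\in\Gamma(M)$, $k\ge3$ and an $\omega$-tame $J$, let $\Mbar_{0,k}(M,A)$ be the moduli space of $k$-pointed stable maps of class $A$. We push forward its virtual class by the stabilization and evaluation maps to get
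$$
\GW^M_{A,k}=(\mathrm{st}\times\ev)_*[\Mbar_{0,k}(M,A)]^{vir}\in H_*(\Mbar_{0,k}\times M^k;\Q).
$$
The invariant of a homology class is the finite sum of the $\GW^M_{A,k}$ over the $A$ in that homology class.

Let $\Gamma_+(M)$ be the monoid generated by the classes $A$ for which some $\GW^M_{A,k}$ is nonzero. By Gromov compactness the formal sums $\sum_{A\in\Gamma_+(M)}c_Ae^A$, $c_A\in\Q$, form a ring $\Lambda(M)$. We give $e^A$ the degree $2c_1(M)(A)$. The classes $\GW^M_{A,3}$ define the quantum product on $QH^*(M)=H^*(M;\Q)\otimes\Lambda(M)$.

\subsection{Main result}

\begin{theorem}\label{main}
Let $\varphi:(M,\omega)\to(M',\omega')$ be a symplectic homeomorphism of closed connected symplectic manifolds. Then there is a homomorphism $\varepsilon:\Gamma(M)\to\{\pm1\}$ such that
$$
\GW^{M'}_{\varphi_*A,\,k}=\varepsilon(A)\,(\id\times\varphi^{k})_*\GW^M_{A,k}
$$
for all $A\in\Gamma(M)$ and $k\geq3$. Moreover $c_1(M')(\varphi_*A)=c_1(M)(A)$ for all $A\in\Gamma(M)$, and $\omega'(\varphi_*A)=\omega(A)$ for all $A\in\Gamma_+(M)$.
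\end{theorem}

Here $\varphi^k=\varphi\times\dots\times\varphi$. The theorem has the following consequences.

\begin{corollary}\label{cor_QH}
The map $a\,e^A\mapsto\varepsilon(A)\,(\varphi^{-1})^*a\;e^{\varphi_*A}$ is a degree preserving ring isomorphism $QH^*(M)\to QH^*(M')$. If $M$ is simply connected, then $M$ is symplectically uniruled if and only if $M'$ is.
\end{corollary}

\begin{corollary}\label{cor_ex}
In every even dimension at least six there is a closed simply connected manifold with two symplectic forms $\omega_1,\omega_2$, such that no deformation of $\omega_1$ is symplectically homeomorphic to a deformation of $\omega_2$.
\end{corollary}

We do not know whether $\varepsilon$ can be nontrivial, and we prove nothing in higher genus (see Remark \ref{rem_limits}).

\medskip
The proof does not move curves from $M$ to $M'$. Near the graph of $\varphi$ in $M'\times M$, the forms $t\omega'+(1-t)\omega$ join a symplectic fibration over $M$ to a symplectic fibration over $M'$. This neighborhood has no invariants, because its fibres are small and curves can leave it. We replace the small fibres by complete ones, modelled on a product of hyperbolic planes, using only the $C^0$-smallness of the $g_{ij}$ (\S\ref{s_glue}). The resulting manifolds have invariants, and at each end of the deformation these are the invariants of the base (\S\ref{s_lemmas}). The theorem is proved in \S\ref{s_proof}. In \S\ref{s_ext} we extend it to arbitrary $C^0$-small perturbations of an atlas.

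The enlargement of the fibres is inspired by Kirby's torus trick \cite{K} and its hyperbolic version due to Sullivan \cite{Su}. It uses Banyaga's fragmentation argument \cite{B}.

\section{Some important lemmas}\label{s_lemmas}

In this section we compute the invariants of a fibration with complete contractible fibres.

\subsection{Invariants of manifolds with bounded geometry}

Let $Z$ be a connected manifold, homotopy equivalent to a closed manifold, with a metric of \emph{bounded geometry}. This means that the metric is complete, its injectivity radius is positive, and its curvature is bounded with all derivatives. A tensor is called \emph{bounded} if it and each of its covariant derivatives are bounded. A map is bounded if its differential is. A symplectic form $\Omega$ is \emph{uniform} if $\Omega$ and $\Omega^{-1}$ are bounded.

For uniform $\Omega$ we use bounded almost complex structures $J$ with $\Omega(\xi,J\xi)\ge c|\xi|^2$ for some $c>0$. They form a nonempty connected set. By the monotonicity lemma \cite{Si}, the diameter of a closed connected $J$-curve is bounded in terms of its area. So $\ev_1:\Mbar_{0,k}(Z,A)\to Z$ is proper.

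We recall the global Kuranishi charts of \cite[\S6]{AMS1}, \cite[\S4]{AMS2} and \cite{HS}. They are written there for closed targets. We need them only for the curves whose first marked point lies in a given compact set. All these curves lie in a compact part of $Z$, so the construction is the same. Invariants of such noncompact targets were first defined in \cite{Lu}.

Choose a Hermitian line bundle $L$ with a connection whose curvature form tames $J$, and let $d$ be its degree on $A$. Let $\mathcal F$ be the manifold of $k$-pointed genus zero stable maps $\iota:C\to\C P^d$ of degree $d$ that lie in no hyperplane. Let $\mathcal C$ be its universal curve and $G=PU(d+1)$. Choose a finite dimensional complex $G$-invariant space $K$ of inhomogeneous terms, that is, of sections of $\Lambda^{0,1}\otimes TZ$ over $\mathcal C\times Z$ supported away from the nodes. Let
$$
\T=\{(\iota,u,\kappa)\;|\;\iota\in\mathcal F,\ u:C\to Z \mbox{ of class } A,\ \kappa\in K,\ \bar\p_Ju+\kappa=0\},
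$$
where $u^*L$ and $\iota^*\mathcal O(1)$ are required to have the same degree on each component. Then $\iota$ determines a basis of $H^0(C,u^*L)$ up to scale. Let $\mu$ be the trace-free part of the logarithm of its Gram matrix, computed with the pull-back of the curvature form. We use the following results of the papers just cited.

\begin{theorem}\label{known}
\begin{itemize}
\item[(1)] The moduli space is $\{\kappa=0,\ \mu=0\}/G$. One can choose $K$ so that the linearized equation is surjective along any given compact set of solutions. Where it is surjective, $\T$ is an oriented topological manifold of the expected dimension and $\T/G$ is a topological orbifold, and the points with smooth domain form a dense open smooth manifold.
\item[(2)] The virtual class is the cap product of $[\T/G]$ with the pull-back of the Thom class by $(\kappa,\mu)$. Let $a\in H_*(Z;\Q)$ have Poincar\'e dual $\alpha\in H^*_c(Z;\Q)$. Then
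$$
\GW^{Z,\Omega}_{A,k}(a)=(\mathrm{st}\times\ev)_*\big(\ev_1^*\alpha\cap[\Mbar_{0,k}(Z,A)]^{vir}\big)\in H_*(\Mbar_{0,k}\times Z^k;\Q)
$$
does not depend on $J$, $L$ and $K$. It is constant along any smooth path of symplectic forms which are uniform with common bounds.
\end{itemize}
\end{theorem}

For closed $Z$ and $a=[Z]$ this is the class $\GW^Z_{A,k}$.

\subsection{Counting holomorphic lifts}

Let $(B,\omega_B)$ be a closed connected symplectic manifold. We call $(\pi,\sigma)$ a \emph{uniform fibration} over $B$ if
\begin{itemize}
\item $\pi:Z\to B$ is a bounded submersion with contractible fibres, and $d\pi$ has a bounded right inverse;
\item $\sigma$ is a bounded closed two-form on $Z$ whose restriction to $T^vZ=\ker d\pi$ has a bounded inverse.
\end{itemize}
Then $\pi$ is a fibre bundle and a homotopy equivalence, and we identify $\Gamma(Z)$ with $\Gamma(B)$. Let $2N$ be the dimension of the fibres. The $\sigma$-orthogonal complement of $T^vZ$ is a bounded horizontal distribution. Choose a bounded $\sigma$-compatible complex structure $J^v$ on $T^vZ$.

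Let $v:C\to B$ be a smooth map from a curve of genus zero. A lift $u:C\to Z$ of $v$ is called \emph{holomorphic} if the vertical part $d^vu$ of $du$ is complex linear. For such a lift
\begin{equation}\label{energy}
\int_C|d^vu|^2\le \mathsf C\Big(\Big|\int_Cu^*\sigma\Big|+\int_C|dv|^2\Big),
\end{equation}
and $\int u^*\sigma$ depends only on the class of $v$. The fibres contain no nonconstant $J^v$-spheres, since $\sigma$ is exact on them. The next lemma is Seidel's invertibility argument \cite{Se}, see also \cite{LMP}.

\begin{lemma}\label{lifts}
The class $c_1(T^vZ)$ vanishes on $\Gamma(B)$. For $v:S^2\to B$ and $w\in\pi^{-1}(v(0))$, the algebraic number $n(v)$ of holomorphic lifts with $u(0)=w$ is $\pm1$. It defines a homomorphism $n:\Gamma(B)\to\{\pm1\}$.
\end{lemma}

\begin{proof}
Holomorphic lifts of $v$ are holomorphic sections of $v^*Z\to S^2$. This manifold has bounded geometry, and its almost complex structure is tamed by the sum of $\sigma$ and a large area form on $S^2$. By \eqref{energy}, monotonicity and the absence of bubbles, the space of lifts with $u(0)=w$ is compact. The same holds for compact families of $v$ and $w$, and after adding a compactly supported vertical inhomogeneous term.

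For a generic such term the space is an oriented manifold of dimension $2c(v)$, where $c(v)$ is the value of $c_1(T^vZ)$ on the class of $v$. So $n(v)$ is defined when $c(v)=0$. It depends only on the free homotopy class of $v$. If $v$ is constant, the only lift through $w$ is constant and regular, so $n(v)=1$.

Suppose that $v(\infty)=v'(0)$ and $c(v)+c(v')=0$, and let $v\#v'$ be the connected sum. By the gluing theorem (\cite[Chapters 10 and 11]{MS}), for generic data $n(v\#v')$ is the algebraic number of pairs of lifts $(u,u')$ of $(v,v')$ with
\begin{equation}\label{pairs}
u(0)=w,\qquad u'(0)=u(\infty).
\end{equation}
Take for $v'$ the reflection of $v$ in the equator. Then $v\#v'$ is null-homotopic, so the number of pairs is $1$. If $c(v)<0$ there is no $u$ at all. Hence $c(v)\ge0$ for every $v$, and therefore $c=0$.

Now \eqref{pairs} gives $n(v\#v')=n(v)n(v')$ for all $v,v'$. The integer $n(v)$ is thus invertible, and the lemma follows.
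\end{proof}

\subsection{Invariants of a uniform fibration}

Let $a_B\in H_*(Z;\Q)$ be the class with $\pi_*a_B=[B]$. The following is a virtual push-forward formula; compare \cite{Ma} in algebraic geometry.

\begin{lemma}\label{fibration}
Let $(\pi,\sigma)$ be a uniform fibration. There is $c_0>0$ such that for $0<c\le c_0$ the form $\Omega=\pi^*\omega_B+c\,\sigma$ is a uniform symplectic form, and
$$
c_1(Z,\Omega)(A)=c_1(B)(A),\qquad
(\id\times\pi^k)_*\GW^{Z,\Omega}_{A,k}(a_B)=n(A)\,\GW^B_{A,k}
$$
for all $A$ and $k$. The constant $c_0$ depends on $\sigma$ only through the sup norms of $\sigma$ and $(\sigma|_{T^vZ})^{-1}$.
\end{lemma}

\begin{proof}
Let $J_B$ be $\omega_B$-tame, and let $J$ be the sum of its horizontal lift and $J^v$. The horizontal and vertical spaces are $\Omega$-orthogonal. So for small $c$ the form $\Omega$ is uniform and tames $J$. The first equality follows from Lemma \ref{lifts}. The projection $\pi$ is holomorphic and contracts no nonconstant $J$-sphere. Hence the stable maps to $Z$ are exactly the holomorphic lifts of the stable maps to $B$, with the same domain. We compare the virtual classes in three steps.

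\medskip\noindent{\bf Step 1.} Take a chart $\T_B$ for $\Mbar_{0,k}(B,A)$, built from $L$ and $K$. Shrink it to a relatively compact invariant neighborhood of the zero set. Let $\alpha\in H_c^{2N}(Z;\Q)$ be dual to $a_B$, and represent it by a form with compact support $P$. Since $a_B$ is the class of a section, $\alpha$ has integral $1$ on each fibre.

Let $\mathcal X$ be the set of $(\iota,u,\kappa)$ such that $(\iota,\pi u,\kappa)\in\overline{\T_B}$, $u$ is a holomorphic lift of $\pi u$, and $\ev_1(u)\in P$. These $u$ solve $\bar\p_Ju+\tilde\kappa=0$, where $\tilde\kappa$ is the horizontal lift of $\kappa$. So their graphs are holomorphic curves in $\mathcal C\times Z$ for a compact family of tame structures. By \eqref{energy} and monotonicity, Gromov compactness applies to them. A new bubble would lie in a fibre, so there is none. Thus $\mathcal X$ is compact.

Choose a finite dimensional complex invariant space $K'$ of vertical inhomogeneous terms which makes the linearized equation for lifts surjective along $\mathcal X$. Let $\T_Z$ be the space of solutions of
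$$
\bar\p_Ju+\tilde\kappa+\kappa'=0,\qquad \kappa\in K,\ \kappa'\in K',
$$
that are near $\mathcal X\times\{0\}$ and satisfy $(\iota,\pi u,\kappa)\in\T_B$. The linearized equation is triangular with surjective diagonal entries, so it is surjective. We get an equivariant map
$$
\Pi:\T_Z\to\T_B,\qquad \Pi(\iota,u,\kappa,\kappa')=(\iota,\pi u,\kappa).
$$
By Lemma \ref{lifts} its relative dimension is $2N+\dim_\R K'$. Over the points with smooth domain it is a smooth submersion, compatible with the complex orientations.

\medskip\noindent{\bf Step 2.} We claim that the virtual class for $Z$ may be computed with the section $(\kappa,\kappa',\mu_B\circ\Pi)$. Write $\sigma=\pi^*\sigma_B+d\beta$ with $\sigma_B$ closed, and let $\Omega_L$ be the curvature form of $L$. Adding a multiple of $\beta$ to the pulled back connection on $\pi^*L$ gives a connection with curvature form
$$
\pi^*\Omega_L+s\,d\beta=\pi^*(\Omega_L-s\sigma_B)+s\sigma .
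$$
This tames $J$ for small $s>0$, so the corresponding map $\mu_s$ is allowed in Theorem \ref{known}. The maps $\mu_s$ depend continuously on $s\ge0$, and $\mu_0=\mu_B\circ\Pi$. For small $s\ge 0$ the zero sets of $(\kappa,\kappa',\mu_s)$ in $\ev_1^{-1}(P)$ form a compact family in $\T_Z$. The claim follows from the homotopy invariance of the Thom class.

\medskip\noindent{\bf Step 3.} Let $\vartheta$ be the pull-back of the Thom class of $K'$ by $\kappa'$. The class $\vartheta\cup\ev_1^*\alpha$ has degree $2N+\dim_\R K'$. It is supported on $\mathcal X\times\{0\}$, hence properly over $\T_B$. Therefore
$$
\Pi_*\big((\vartheta\cup\ev_1^*\alpha)\cap[\T_Z/G]\big)
$$
is a Borel-Moore class of top degree on $\T_B/G$. It is thus a locally constant multiple of $[\T_B/G]$.

We compute the multiple at a point $(\iota,v,\kappa)$ with smooth domain. It is the integral of $\vartheta\cup\ev_1^*\alpha$ over the fibre of $\Pi$. This is the algebraic number of lifts of $v$ through a generic point, for a small generic $\kappa'$. So it equals $n(v)=n(A)$.

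The maps $\kappa$, $\mu_0$, $\mathrm{st}$ and $\pi^k\circ\ev$ all factor through $\Pi$. The projection formula now gives the second equality.
\end{proof}

\section{Gluing of small structures}\label{s_glue}

Fix $T\ge2$ and put $I=[-T,T]$ and $\tau=t(1-t)$ for $t\in I$. Let $\HH=\R\times(0,\infty)$, with coordinates $(q,p)$, area form $dp\wedge dq$ and metric $p^2dq^2+p^{-2}dp^2$. This is the hyperbolic plane. The area form and the metric are invariant under translations in $q$ and under
$$
\delta(q,p)=(2q,\;p/2).
$$
We write $D_r\subset\C$ for the open disc of radius $r$.

\subsection{Small maps and structures}

A \emph{model} is a product $Y=I\times M\times F$, where $(F,\omega_F)$ is a product of copies of $\C$, of the flat cylinder $(\R/\Z)\times\R$ and of $\HH$. We give $Y$ a product metric and denote by $\pr$ its projection to $M$. The slice $Y_t=\{t\}\times M\times F$ carries the closed form
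\begin{equation}\label{model}
\Omega_t=\omega+\tau\,\omega_F ,
\end{equation}
which is symplectic for $t\ne0,1$. For subsets of $Y$ we write $V\Subset U$ if $U$ contains the $\rho$-neighborhood of $V$ for some $\rho>0$. No compactness is implied.

A map between open subsets of models is \emph{admissible} if it is a bounded local diffeomorphism, the inverse of its differential is bounded, and it preserves $t$ and the forms $\Omega_t$. It is \emph{vertical} if moreover it commutes with $\pr$ on the slices $t=0$ and $t=1$.

A \emph{small map} on an open set $U$ is a sequence $G=(G^\nu)$ with the following property. For every open $V\Subset U$, the map $G^\nu$ is an admissible embedding $V\to Y$ for all large $\nu$, and
$$
\sup_{y\in V}d(G^\nu(y),y)\longrightarrow0 .
$$
The bounds on the derivatives of $G^\nu$ may depend on $\nu$ in any way. We identify two small maps if on every $V\Subset U$ they agree for large $\nu$. By a degree argument on balls of a fixed small radius, the small maps on $U$ form a group.

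A finite family of open sets $U_a\subset U$ is a \emph{cover} of $U$ if every $V\Subset U$ is a union of sets $V_a\Subset U_a$. Small maps on the members of a cover which agree on the overlaps patch to a small map on $U$. Indeed, the patched map is injective because it is close to the identity and injective on balls of a fixed radius.

A \emph{structure} $S$ on $U$ consists of a cover by \emph{charts} $U_a$, indices $i(a)$ with $\pr(U_a\cap Y_1)\subset O_{i(a)}$, and small maps $G_{ab}$ on $U_a\cap U_b$, such that
\begin{align}
&G_{aa}=\id,\qquad G_{ab}\circ G_{bc}=G_{ac}\quad\mbox{on } U_a\cap U_b\cap U_c,\label{cocycle}\\
&\pr\circ G_{ab}=\pr\ \mbox{ on } Y_0,\qquad f_{i(a)}\circ\pr\circ G_{ab}=f_{i(b)}\circ\pr\ \mbox{ on } Y_1.\label{ends}
\end{align}
Two structures on $U$ are \emph{isomorphic} if their charts together are the charts of a structure that extends both. This relation is transitive, by the patching just described. Shrinking the charts to a smaller cover gives an isomorphic structure. Structures restrict to open subsets, and we use two further operations.

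\medskip\noindent\emph{Pull-back.} Let $\psi:U'\to U$ be vertical and $V\Subset U'$. On the balls of a fixed small radius about the points of $V$, the map $\psi$ is injective, and their images contain balls of a fixed radius. So for a small map $G$ the formula $\psi^{-1}G\psi$, with the local inverse of $\psi$, defines a small map. In this way structures and their isomorphisms pull back to $U'$. We write $\psi^*S$.

\medskip\noindent\emph{Gluing.} Let $\{U',U''\}$ be a cover of $U$. Structures on $U'$ and $U''$, with an isomorphism over $U'\cap U''$, define a structure on $U$. Its charts are those of the two given structures.

\medskip
Each operation is performed on whole sequences, and we perform finitely many of them. The index $\nu$ is fixed only at the very end.

\subsection{Invariance under Hamiltonian isotopies}

For a bounded function $H$ on $Y$, let $X^M_H$ and $X_H^F$ be its Hamiltonian vector fields along the factors $(M,\omega)$ and $(F,\omega_F)$. Put
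$$
X_H=\tau X_H^M+X_H^F .
$$
On $Y_t$ this is a Hamiltonian vector field of $\tau H$ for $\Omega_t$. It is tangent to $F$ when $t=0,1$. So its flow consists of vertical diffeomorphisms.

\begin{lemma}\label{ham}
Let $S$ be a structure on $U$. Let $H_s$, $s\in[0,1]$, be a bounded family of functions supported in a set $V\Subset U$, and let $\psi$ be the time one map of $X_{H_s}$. Then $\psi^*S$ is isomorphic to $S$.
\end{lemma}

\begin{proof}
First let $\psi$ be any vertical diffeomorphism supported in a set $W\Subset U_a$. Choose a closed set $W'$ with $W\Subset W'\Subset U_a$, and replace $U_b$ by $U_b\setminus W'$ for all $b\neq a$. This is still a cover. Now $\psi$ maps each chart to itself, and it is the identity on the overlap of any two different charts. So the pull-back has the same charts and the same transition maps.

It remains to write the given $\psi$ as a finite product of such diffeomorphisms. Number the charts $1,\dots,m$. Choose bounded functions $\chi_a$ with $\mathrm{supp}\,\chi_a\Subset U_a$ and $\sum\chi_a=1$ on $V$. Let $\psi_{a,s}$ be the flow of $(\chi_1+\dots+\chi_a)H_s$, with $\psi_{0,s}=\id$. By subdividing the time interval we may assume that all these flows move points by less than a given $\rho>0$.

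The isotopy $\psi_{a-1,s}^{-1}\circ\psi_{a,s}$ is generated by the vector field $\psi_{a-1,s}^*X_{\chi_aH_s}$. So it is supported in the $\rho$-neighborhood of $\mathrm{supp}\,\chi_a$, which is $\Subset U_a$ for small $\rho$. The product of these isotopies for $a=1,\dots,m$ is the flow of $H_s$.
\end{proof}

\subsection{Gluing along the hyperbolic plane}

The next lemma is the main step.

\begin{lemma}\label{complete}
Let $S$ be a structure on $I\times M\times D_r^N$. Then there is a structure $\hat S$ on the whole of $I\times M\times\HH^N$ with the following property. There are a point $y_0\in\HH^N$ and a symplectic embedding $\chi$ of a neighborhood $O$ of $y_0$ into $D_r^N$, with $\chi(y_0)=0$, such that $\hat S=(\id\times\chi)^*S$ on $I\times M\times O$.
\end{lemma}

\begin{proof}
We replace one disc at a time. So let $X=I\times M\times\HH^j$ and let $S$ be a structure on $X\times D_r\times D_r^l$. We construct a structure on $X\times\HH\times D^l_{r/2}$. Maps of the middle factor are extended by the identity on the other factors, and then they are vertical.

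Lemma \ref{annulus} in the Appendix gives numbers $0<\eta<b/4$ and bounded area preserving immersions
$$
R:(\R/\Z)\times(0,3b)\to D_r,\qquad R_s:C^+=(\R/\Z)\times(2b-2\eta,2b+2\eta)\to D_r,\quad s\in[0,1].
$$
They satisfy $R(0,3b/2)=0$, $R_0=R$ and $R_1=R\circ\delta$. Moreover $R_s^*\lambda-R_0^*\lambda$ is exact, where $\lambda$ is a primitive of the area form of $\C$. Put $C=(\R/\Z)\times(2b-\eta,2b+\eta)$.

\medskip\noindent{\bf Step 1.} We show that
\begin{equation}\label{iso}
R_0^*S\cong R_1^*S\quad\mbox{ on } X\times C\times D^l_{r/2}.
\end{equation}
Define a vector field $\xi_s$ on $C^+$ by $dR_s(\xi_s)=-\p_sR_s$. Then $\p_s(R_s^*\lambda)=-\mathcal L_{\xi_s}R_s^*\lambda$ is exact. By Cartan's formula $\xi_s$ has a Hamiltonian. Multiply it by a cutoff function compactly supported in $C^+\times D_r^l$ and equal to $1$ near the closure of $C\times D^l_{r/2}$.

Let $\psi$ be the flow of the resulting functions from time $s$ to time $s'$. If $|s-s'|$ is smaller than a fixed constant, the trajectories that start in $X\times C\times D^l_{r/2}$ stay where the cutoff function is $1$. Then $R_{s'}\circ\psi=R_s$ on this set. Apply Lemma \ref{ham} on $X\times C^+\times D_r^l$ and restrict. We get
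$$
R_s^*S=\psi^*R_{s'}^*S\cong R_{s'}^*S\quad\mbox{ on } X\times C\times D^l_{r/2}.
$$
Finitely many such steps give \eqref{iso}.

\medskip\noindent{\bf Step 2.} Consider the strips
$$
\Sigma_0=\R\times(b-\eta/2,\;2b+\eta),\qquad \Sigma_m=\delta^{-m}(\Sigma_0)\subset\HH,\quad m\in\Z .
$$
Only consecutive strips meet. We have $\Sigma_m\cap\Sigma_{m+1}=\delta^{-m}(\tilde C)$, where $\tilde C=\R\times(2b-\eta,2b+\eta)$ is the universal cover of $C$. Let $\HH'$ be the union of the strips with $m$ even, and $\HH''$ the union of those with $m$ odd. Since $\delta$ is an isometry, $\{\HH',\HH''\}$ is a cover of $\HH$ in our sense.

Define $R':\HH'\to D_r$ and $R'':\HH''\to D_r$ by the formula $R\circ\delta^m$ on $\Sigma_m$. Define $\varpi:\HH'\cap\HH''\to C$ on $\Sigma_m\cap\Sigma_{m+1}$ as $\delta^m$ followed by the covering map. These three maps are admissible, because their bounds do not depend on $m$.

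On $\Sigma_m\cap\Sigma_{m+1}$ the maps $R'$ and $R''$ are $R_0\circ\varpi$ and $R_1\circ\varpi$, in an order given by the parity of $m$. So the pull-back by $\varpi$ of the single isomorphism \eqref{iso} identifies $(R')^*S$ with $(R'')^*S$ over $\HH'\cap\HH''$. Gluing gives a structure on $X\times\HH\times D^l_{r/2}$.

The point $(0,3b/2)$ has a neighborhood that meets only $\Sigma_0$. There the new structure is $R^*S$. This gives the last assertion.
\end{proof}

\subsection{The glued manifold}

Let $S$ be a structure on the whole model $Y=I\times M\times\HH^N$. Choose open sets $V_a^-\Subset V_a\Subset V_a^+\Subset U_a$ such that the $V_a^-$ cover $Y$. Take $\nu$ so large that the $G_{ab}^\nu$ are defined on $V_a^+\cap V_b^+$, satisfy \eqref{cocycle} and \eqref{ends} there, and move points much less than the margins in these inclusions.

Identify $y\in V_b\cap V_a^+$ with $G^\nu_{ab}(y)$ whenever the latter lies in $V_a$. This is an equivalence relation on $\coprod V_a$ with closed graph. So the quotient $\mathcal Z$ is a Hausdorff manifold, with charts $\jmath_a:V_a\to\mathcal Z$. The function $t$ and the forms $\Omega_t$ descend to $\mathcal Z$.

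Every point of $\mathcal Z$ is the centre of a ball of a fixed radius in some chart, and the transition maps are bounded. Patching the metrics of the charts by a bounded partition of unity thus gives metrics of bounded geometry on the slices $\mathcal Z_t$. Patching the vector fields $\p/\p t$ gives a bounded vector field $\zeta$. Its flow identifies all the slices with one manifold $Z$ by bounded diffeomorphisms. We regard the $\Omega_t$ as a smooth bounded family of closed forms on $Z$.

\begin{lemma}\label{glued}
For large $\nu$ the following hold.
\begin{itemize}
\item[(a)] On each compact subset of $I\setminus\{0,1\}$ the $\Omega_t$ are uniform symplectic forms with common bounds.
\item[(b)] There are maps $\pi_0:Z\to M$ and $\pi_1:Z\to M'$ with $\Omega_0=\pi_0^*\omega$ and $\Omega_1=\pi_1^*\omega'$. For $e=0,1$ the pair $(\pi_e,\p_t\Omega_t|_{t=e})$ is a uniform fibration.
\item[(c)] $\pi_0$ is homotopic to $\varphi^{-1}\circ\pi_1$.
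\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is clear from \eqref{model}. By \eqref{ends}, the maps $\pr$ on the charts of $\mathcal Z_0$ patch to a map $\pi_0$, and the maps $f_{i(a)}\circ\pr$ on the charts of $\mathcal Z_1$ patch to a map $\pi_1$. They are bounded submersions whose differentials have bounded right inverses. They pull back $\omega$ and $\omega'$ to $\Omega_0$ and $\Omega_1$.

In a chart write $\zeta=\p/\p t+\zeta'$, with $\zeta'$ tangent to the slices. On $Z$ the derivative at $t=e$ is then given in this chart by
$$
\p_t\Omega_t|_{t=e}=\tau'(e)\,\omega_F+d\big(i_{\zeta'}\pr^*\omega\big).
$$
The one-form $i_{\zeta'}\pr^*\omega$ restricts to zero on the fibres. So the derivative restricts to $\pm\omega_F$ on them.

The fibre of $\pi_1$ over $x'$ is glued from the open sets
$$
\{y\in\HH^N\;|\;(1,x_a,y)\in V_a\},\qquad x_a=f_{i(a)}^{-1}(x'),
$$
where we omit $a$ if $x_a$ does not exist. By \eqref{P1} and \eqref{P2}, the point $x_a$ is close to $\varphi^{-1}(x')$, and it exists whenever $\varphi^{-1}(x')\in\pr(V_a\cap Y_1)$. So these sets cover $\HH^N$ with a Lebesgue number independent of $\nu$ and $x'$. They are glued by maps that tend uniformly to the identity. By Lemma \ref{interpolation} the fibre is homotopy equivalent to $\HH^N$, hence contractible. The same argument applies to $\pi_0$. This proves (b).

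Finally Lemma \ref{interpolation} gives $h:\mathcal Z\to Y$ with all $h\circ\jmath_a$ uniformly close to the identity. The map $\pr\circ h$ is uniformly close to $\pi_0$ on $\mathcal Z_0$, and to $\varphi^{-1}\circ\pi_1$ on $\mathcal Z_1$. Uniformly close maps to $M$ are homotopic, and (c) follows.
\end{proof}

\section{Deformation from $M$ to $M'$}\label{s_proof}

In this section we prove Theorem \ref{main}. We first construct the structure to which \S\ref{s_glue} is applied.

\subsection{A neighborhood of the graph}

Choose a symplectic vector bundle $(E,\omega_E)$ over $M$ and a symplectic trivialization $TM\oplus E=M\times\C^N$. Choose a symplectic connection $\nabla$ on $E$, and let $\lambda_E=\frac12\omega_E(w,\nabla w)$, a one-form on the total space. Along the zero section $d\lambda_E$ equals $\omega_E$ on the fibres and has $TM$ as its kernel. Let $x_1,x_2:M\times E\to M$ be the two projections, and put
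$$
\Theta_t=t\,x_1^*\omega+(1-t)\,x_2^*\omega+\tau\,d\lambda_E .
$$
Let $\omega_o$ be the standard form on $\C^N$. We need a symplectic neighborhood theorem which remains valid at the degenerate values $t=0,1$.

\begin{lemma}\label{normal}
There are $r>0$ and a smooth family of open embeddings $\Psi_t:M\times D^N_{2r}\to M\times E$, $t\in I$, such that $\Psi_t(x,0)=(x,0_x)$ and
$$
\Psi_t^*\Theta_t=\omega+\tau\omega_o,\qquad x_2\circ\Psi_0=\pr,\qquad x_1\circ\Psi_1=\pr .
$$
\end{lemma}

\begin{proof}
Write $y=(v,w)\in T_xM\oplus E_x=\C^N$ and define
$$
\Phi_t(x,y)=\big(\exp_x((1-t)v),\;\tilde w\big),
$$
where $\tilde w$ is the parallel transport of $w$ along the geodesic to $\exp_x(-tv)$. This is an open embedding near $y=0$. We have $x_2\circ\Phi_0=\pr$ and $x_1\circ\Phi_1=\pr$. So $\Phi_t^*\Theta_t-\omega$ vanishes for $t=0,1$, and
$$
\Phi_t^*\Theta_t=\omega+\tau\beta_t
$$
for a smooth family of closed forms $\beta_t$.

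At $y=0$ the differential of $\Phi_t$ sends $(\dot x,\dot v,\dot w)$ to $(\dot x+(1-t)\dot v,\ \dot x-t\dot v,\ \dot w)$. In $\Phi_t^*\Theta_t$ the terms that mix $\dot x$ and $\dot v$ cancel, and the $\dot v$ term has the coefficient $t(1-t)^2+(1-t)t^2=\tau$. Hence $\beta_t=\omega_o$ at all points of $M\times\{0\}$. The radial homotopy formula gives $\beta_t=\omega_o+d\gamma_t$ with $\gamma_t=O(|y|^2)$.

Now use Moser's method with $\beta_{t,s}=\omega_o+s\,d\gamma_t$, $s\in[0,1]$. We define a vector field $\xi$ by
$$
i_\xi\omega+\tau\,(i_\xi\beta_{t,s}+\gamma_t)|_{TM}=0,\qquad (i_\xi\beta_{t,s}+\gamma_t)|_{T\C^N}=0 .
$$
At $y=0$ the matrix of this linear system is $\omega\oplus\omega_o$, for every $t$. So near $y=0$ there is a unique solution, smooth in all variables, and $\xi=O(|y|^2)$. It satisfies $i_\xi(\omega+\tau\beta_{t,s})=-\tau\gamma_t$, and it is tangent to $\C^N$ when $\tau=0$. Let $\Psi_t$ be the composition of $\Phi_t$ with the time one flow of $\xi$.
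\end{proof}

The maps $g_{ij}\times\id$ preserve all the forms $\Theta_t$. On $I\times M\times D_r^N$ put
\begin{equation}\label{initial}
U_i=\{(t,x,y)\;|\;x_1(\Psi_t(x,y))\in O_i\},\qquad G_{ij}=\Psi_t^{-1}\circ(g_{ij}\times\id)\circ\Psi_t ,
\end{equation}
and give $U_i$ the index $i$. The $G_{ij}$ are small maps and satisfy \eqref{cocycle}. The last two equalities of Lemma \ref{normal} give \eqref{ends}. So \eqref{initial} is a structure.

\subsection{The cohomology class of $\Omega_t$}

Apply Lemma \ref{complete} to the structure \eqref{initial}, and Lemma \ref{glued} to the result. For large $\nu$ we get $Z$, $\Omega_t$, $\pi_0$ and $\pi_1$. We identify $\Gamma(Z)$ with $\Gamma(M)$ by $\pi_0$. By Lemma \ref{glued}(c), $\pi_1$ then induces $\varphi_*$.

\begin{lemma}\label{class}
For large $\nu$ we have $\Omega_t(A)=t\,\omega'(\varphi_*A)+(1-t)\,\omega(A)$ for all $A\in\Gamma(M)$ and $t\in I$.
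\end{lemma}

\begin{proof}
Let $y_0$ and $\chi$ be as in Lemma \ref{complete}. Consider the part of $\mathcal Z_t$ that lies near $M\times\{y_0\}$ in the charts. By \eqref{initial}, the maps $(f_i\times\id)\circ\Psi_t\circ(\id\times\chi)$ patch there to a map $\Xi$ into $M'\times E$, and
$$
\Omega_t=\Xi^*\big(t\,\omega'+(1-t)\,\omega+\tau\,d\lambda_E\big).
$$
Let $\bar h:Y\to\mathcal Z$ be given by Lemma \ref{interpolation}. The map $x\mapsto\bar h(t,x,y_0)$ takes values in the domain of $\Xi$, and it is a homotopy inverse of $\pi_0$. Its composition with $\Xi$ is uniformly close to $x\mapsto(\varphi(x),0_x)$, hence homotopic to it. The lemma follows.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}
Let $a\in H_*(Z;\Q)$ be the class with $\pi_{0*}a=[M]$. Since $\varphi$ preserves orientation, Lemma \ref{glued}(c) gives $\pi_{1*}a=[M']$. Put
$$
N_{A,k}(t)=\GW^{Z,\Omega_t}_{A,k}(a),\qquad t\in I\setminus\{0,1\}.
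$$
By Theorem \ref{known} and Lemma \ref{glued}(a), both $N_{A,k}(t)$ and $c_1(Z,\Omega_t)$ are constant on each of the intervals $[-T,0)$, $(0,1)$ and $(1,T]$.

For $e=0,1$ write $\Omega_t=\Omega_e+(t-e)\sigma_t$. The forms $\sigma_t$ are closed and bounded, and they tend uniformly to $\p_t\Omega_t|_{t=e}$ as $t\to e$. So for $t$ near $e$ the pairs $(\pi_e,\pm\sigma_t)$ are uniform fibrations, and Lemma \ref{fibration} holds for them with a common $c_0$. Take $c=|t-e|$. For $t$ close to $e$, on either side, we get
\begin{align}
(\id\times\pi_0^k)_*N_{A,k}(t)&=n_t(A)\,\GW^M_{A,k}, & c_1(Z,\Omega_t)(A)&=c_1(M)(A) &&\mbox{if } e=0,\label{end0}\\
(\id\times\pi_1^k)_*N_{A,k}(t)&=n_t(A)\,\GW^{M'}_{\varphi_*A,k}, & c_1(Z,\Omega_t)(A)&=c_1(M')(\varphi_*A)&&\mbox{if } e=1.\label{end1}
\end{align}
Here $n_t:\Gamma(M)\to\{\pm1\}$ is a homomorphism.

Choose $t_0,t_1\in(0,1)$ close to $0$ and $1$ respectively. Then $N_{A,k}(t_0)=N_{A,k}(t_1)$, and $\pi_1$ is homotopic to $\varphi\circ\pi_0$. So \eqref{end0} and \eqref{end1} give the formula of the theorem with $\varepsilon=n_{t_0}n_{t_1}$. They also give the equality of the first Chern numbers.

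It remains to compare the areas. Let $A\ne0$ and $\GW^M_{A,k}\ne0$. Then also $\GW^{M'}_{\varphi_*A,k}\neq0$. Using \eqref{end0} with $t<0$ and \eqref{end1} with $t>1$, we see that $N_{A,k}(\pm T)\ne0$. So $A$ is represented by a nonconstant stable map for a structure tamed by $\Omega_T$, and also for one tamed by $\Omega_{-T}$. Hence $\Omega_{\pm T}(A)>0$, and Lemma \ref{class} gives
\begin{equation}\label{area}
|\omega'(\varphi_*A)-\omega(A)|<\omega(A)/T .
\end{equation}
The construction can be made for every $T\geq 2$, so the left hand side is zero. The equality extends to $\Gamma_+(M)$ by additivity. \hfill$\Box$

\medskip
\noindent{\bf Proof of Corollary \ref{cor_QH}.}
By Theorem \ref{main}, $\varphi_*$ maps $\Gamma_+(M)$ onto $\Gamma_+(M')$ and preserves $c_1$. Since $\varepsilon$ is a homomorphism, $e^A\mapsto\varepsilon(A)e^{\varphi_*A}$ is an isomorphism $\Lambda(M)\to\Lambda(M')$. The map $\varphi$ preserves the Poincar\'e pairing, so the case $k=3$ of the theorem says that the quantum products correspond. Uniruledness means that some invariant with $A\neq0$ and a point insertion is nonzero. This condition is preserved as well. \hfill$\Box$

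\medskip
\noindent{\bf Proof of Corollary \ref{cor_ex}.}
We use Ruan's examples \cite{R}. Let $X_1$ be the blow-up of $\C P^2$ in eight points and $X_2$ the Barlow surface. The manifolds $X_1\times(S^2)^m$ and $X_2\times(S^2)^m$ are diffeomorphic for $m\ge1$. Give them product K\"ahler forms.

The canonical class of $X_2$ is nef, so all its genus zero invariants with $A\ne0$ vanish for dimension reasons. An exceptional class of $X_1$ has a nonzero invariant. By the product formula \cite{HS}, the classes with nonzero invariants generate a group of rank $m$ for $X_2\times(S^2)^m$, and of rank greater than $m$ for $X_1\times(S^2)^m$. This rank is unchanged by deformations, and by Theorem \ref{main} it is unchanged by symplectic homeomorphisms. \hfill$\Box$

\begin{remark}\label{rem_limits}
The sign enters only through Lemma \ref{lifts}, which shows that $n(v)$ is an invertible integer without computing it. In genus $g>0$ the virtual dimension of the space of lifts through a point is $-2Ng$. So the invariants of $Z$ no longer recover those of the base, and the argument does not apply.
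\end{remark}

\section{Extension}\label{s_ext}

In this section we let the manifold $M'$ vary with $\nu$. Let $(M^\nu,\omega^\nu)$ be closed connected symplectic manifolds of the same dimension as $M$, with continuous maps $\theta^\nu:M^\nu\to M$. We say that they \emph{$C^0$-converge} to $(M,\omega)$ if there are a finite open cover $\{O_i\}$ of $M$ and symplectic embeddings $f_i^\nu:O_i\to M^\nu$ such that
\begin{itemize}
\item $\theta^\nu\circ f_i^\nu\to\id$ uniformly on $O_i$;
\item $(\theta^\nu)^{-1}(C)\subset f_i^\nu(O_i)$ for any compact $C\subset O_i$ and all large $\nu$.
\end{itemize}
For example, this holds if $M^\nu$ is glued from the charts of a fixed Darboux atlas of $M$, by symplectic maps that converge uniformly to the original transition maps.

\begin{theorem}\label{stability}
Suppose that $(M^\nu,\omega^\nu)$ $C^0$-converge to $(M,\omega)$. For all large $\nu$ the map $\theta^\nu$ is a homotopy equivalence, by which we identify $\Gamma(M^\nu)$ with $\Gamma(M)$. There are homomorphisms $\varepsilon^\nu:\Gamma(M)\to\{\pm1\}$ such that
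$$
\big(\id\times(\theta^\nu)^k\big)_*\GW^{M^\nu}_{A,k}=\varepsilon^\nu(A)\,\GW^M_{A,k},\qquad c_1(M^\nu)(A)=c_1(M)(A)
$$
for all $A$ and $k\ge3$. The threshold for $\nu$ does not depend on $A$ or $k$. Moreover $\omega^\nu(A)/\omega(A)\to1$ uniformly in $A\in\Gamma_+(M)\setminus\{0\}$.
\end{theorem}

\begin{proof}
The two conditions are \eqref{P1} and \eqref{P2} with $\theta^\nu$ in place of $\varphi^{-1}$. Nothing else about $\varphi$ was used in \S\ref{s_glue} or in \eqref{initial}. So for large $\nu$ we get uniform fibrations $\pi_0:Z\to M$ and $\pi_1:Z\to M^\nu$, with $\pi_0$ homotopic to $\theta^\nu\circ\pi_1$. Hence $\theta^\nu$ is a homotopy equivalence. Its degree can be computed in one chart $f_i^\nu$, and it is $1$.

In the proof of Lemma \ref{class}, the first component of $x\mapsto\Xi(\bar h(t,x,y_0))$ is a map to $M^\nu$ whose composition with $\theta^\nu$ is close to the identity. So it is a homotopy inverse of $\theta^\nu$, and the lemma holds with $\omega^\nu(A)$ in place of $\omega'(\varphi_*A)$.

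Now \eqref{end0} and \eqref{end1} give the two equalities. For each $T$, the inequality \eqref{area} holds for all large $\nu$ and all nonzero generators $A$ of $\Gamma_+(M)$ at once. This gives the last assertion.
\end{proof}

\section{Appendix}

\subsection{An immersed annulus}

Let $\lambda$ be a primitive of the area form of $\C$. We call $\int_\gamma\lambda$ the area of a closed curve $\gamma$. The cylinder $(\R/\Z)\times\R$ has the form $dp\wedge dq$.

\begin{lemma}\label{annulus}
For every $r>0$ there are numbers $0<\eta<b/4$, an area preserving immersion $R:(\R/\Z)\times[0,3b]\to D_r$ with $R(0,3b/2)=0$, and a smooth family of area preserving immersions
$$
R_s:(\R/\Z)\times[2b-2\eta,2b+2\eta]\to D_r,\qquad s\in[0,1],
$$
such that $R_0=R$, $R_1(q,p)=R(2q,p/2)$, and all the forms $R_s^*\lambda-p\,dq$ are exact.
\end{lemma}

\begin{proof}
The rescaling $R(q,p)\mapsto cR(q,p/c^2)$ preserves the class of area preserving immersions, and it multiplies $b$ by $c^2$. Translations of $\C$ preserve exactness. So it is enough to treat $b=1$, with target $\C$ and without the condition $R(0,3b/2)=0$.

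Take a figure eight curve of area zero. After a rescaling, a tubular neighborhood of it gives an area preserving immersion $R$ of $\{|p|\le3\}$ with $R^*\lambda-p\,dq$ exact. The two curves
$$
\gamma_0(q)=R(q,2),\qquad\gamma_1(q)=R(2q,1)
$$
both have rotation number zero and area $2$. By the Whitney-Graustein theorem \cite{W} they are joined by a regular homotopy $\gamma_s$.

One can increase the area of an immersed curve by any amount, by pushing a short arc out to the appropriate side into a finger with a large round tip. This can be done smoothly in $s$, with no change at $s=0,1$. So we may assume that all $\gamma_s$ have positive area. After a dilation depending on $s$, they all have area $2$.

Tubular neighborhoods now give area preserving immersions $R_s$ of a thin annulus about $\{p=2\}$ that extend $\gamma_s$. The closed forms $R_s^*\lambda-p\,dq$ have period zero, so they are exact.

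At $s=0,1$ these immersions differ from the required ones by area preserving germs $(Q,P)$ that fix the central circle pointwise. Shift the coordinate $p$ so that this circle is $p=0$. The germs $(Q(q,cp),\,P(q,cp)/c)$, $0<c\le1$, preserve area, fix the circle, and extend smoothly to the identity at $c=0$. We insert these two isotopies at the ends of the family, and take $\eta$ small.
\end{proof}

\subsection{Manifolds glued by maps close to the identity}

Let $Q$ be $\HH^N$ or a model. For each $\nu$ let $W^\nu$ be a manifold covered by charts $\jmath_a:V_a\to W^\nu$, where the $V_a$ are open in $Q$ and $a$ runs over a fixed finite set. We assume the following.
\begin{itemize}
\item The $V_a$ cover $Q$ with a Lebesgue number independent of $\nu$.
\item If $\jmath_a(y)=\jmath_b(y')$ then $d(y,y')=o(1)$, uniformly as $\nu\to\infty$.
\item For each $\rho>0$ and large $\nu$: if $y\in V_b$ and the $\rho$-ball about $y$ lies in $V_a$, then $\jmath_b(y)\in\jmath_a(V_a)$.
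\end{itemize}

\begin{lemma}\label{interpolation}
For large $\nu$ there are homotopy inverse maps $h:W^\nu\to Q$ and $\bar h:Q\to W^\nu$ such that $h\circ\jmath_a$ and $h\circ\bar h$ tend uniformly to the identity. If $Q$ is a model and the gluing preserves $t$, then so do $h$ and $\bar h$.
\end{lemma}

\begin{proof}
Let $h(w)$ be the Riemannian centre of mass of the points $\jmath_a^{-1}(w)$, weighted by a partition of unity on $W^\nu$. Then $h\circ\jmath_a\to\id$. Choose open sets $V_a'\Subset V_a''\Subset V_a$, with margins independent of $\nu$, such that the $V_a'$ cover $Q$. For large $\nu$, any $w$ with $h(w)$ within $o(1)$ of $V''_a$ lies in the chart $\jmath_a$.

We define $\bar h$ by induction on $a$. Suppose it is defined on an open set $N\Supset V_1'\cup\dots\cup V'_{a-1}$, with $h\circ\bar h\to\id$. Take an intermediate open set $N'$, and a cutoff function $\chi$ supported in $N$ and equal to $1$ on $N'$. Keep $\bar h$ on $N'$. For $y\in V_a''$ let the new value be the image under $\jmath_a$ of the point at time $\chi(y)$ on the short geodesic from $y$ to $\jmath_a^{-1}\bar h(y)$. Where $\chi(y)=0$ this means $\jmath_a(y)$. This defines $\bar h$ on $N'\cup V_a''$. There are finitely many steps, so in the end $h\circ\bar h\to\id$ on $Q$. In particular $h\circ\bar h$ is homotopic to the identity.

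Next let $u:W^\nu\to W^\nu$ satisfy $d(h\circ u,h)=o(1)$, as $\bar h\circ h$ does. Take cutoff functions $\chi_a$ supported in $V_a''$ and equal to $1$ on $V'_a$. In the chart $\jmath_a$, move $u(w)$ along the geodesic towards $w$ for the time $\chi_a(h(w))$. The new map is homotopic to $u$ and satisfies the same estimate. It is the identity on $h^{-1}(V_a')$ and wherever $u$ was the identity. Doing this for each $a$ in turn deforms $u$ to the identity.

Geodesics and centres of mass preserve the slices of a model, which gives the last assertion.
\end{proof}

\end{document}
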